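\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathbf n}

\begin{document}

\title{Square root cancellation on analytic 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Suppose that $\Phi$ is a real analytic map from an open neighborhood of $[0,1]^d$ to $\R^c$, with graph $M$. We say that $M$ has \emph{square root cancellation in $L^q$} if there is a constant $C$ such that
\begin{equation}\label{sqrt}
\Big(\frac1{|B|}\int_B\Big|\sum_{u\in\Lambda}a_ue^{2\pi i x\cdot(u,\Phi(u))}\Big|^q dx\Big)^{1/q}
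\le C_\eps\,\delta^{-\eps}\Big(\sum_{u\in\Lambda}|a_u|^2\Big)^{1/2}
\end{equation}
for all $\eps>0$, all $0<\delta<1/2$, all $\delta$-separated sets $\Lambda\subset[0,1]^d$, all coefficients $a_u$, and all balls $B$ of radius at least $\delta^{-C}$.

Arithmetic progressions on a line segment violate (\ref{sqrt}) for every $q>2$. Lattice points on the paraboloid violate it for $q>2(d+2)/d$. The discrete restriction problem which we consider is whether (\ref{sqrt}) holds up to this exponent whenever $M$ contains no line segment.

For hypersurfaces with definite second fundamental form, this follows from the $\ell^2$ decoupling theorem of Bourgain and Demeter \cite{BD1}. For plane curves it follows from decoupling into flat pieces \cite{Y}. Guth, Maldague and Oh proved it for graphs of polynomials in $\R^3$ \cite[Corollary 1.3]{GMO}. They did so by constructing an $\ell^2$ decoupling of any smooth surface into overlapping flat pieces, a notion which goes back to \cite{BDK}. They also showed that no such decoupling exists for hyperbolic paraboloids in $\R^n$ with $n\ge4$.

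Decoupling in $\ell^q$ is known for nonvanishing Gaussian curvature \cite{BD2} and for all smooth hypersurfaces in $\R^4$ \cite{LY}, but it does not give (\ref{sqrt}). Related bounds for additive energy on algebraic surfaces are proved in \cite{JW}.

In this paper we solve the problem for 4-folds, in any codimension and with no hypothesis on curvature. The proof is by induction, so the statements include the lower dimensions.

\begin{Theorem}\label{T1}
Suppose that $1\le d\le4$ and that $M$ contains no line segment. Then $M$ has square root cancellation in $L^q$ for $2\le q\le 2(d+2)/d$. In particular, an analytic 4-fold without line segments has square root cancellation in $L^3$.
\end{Theorem}

This is a consequence of a theorem which allows lines. A \emph{weight} is a bounded measurable function $w\ge0$ on $\R^N$ with compact support. Let $\cE(w)$ be the least constant in
$$
\|(fw)^\vee\|_q^2\le \cE(w)\int|f|^2w.
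$$
For $R\subset\R^n$ with $n\le N$, write $w|R=w1_{R\times\R^{N-n}}$.

\begin{Theorem}\label{T2}
Suppose that $1\le d\le4$, $2<q\le2(d+2)/d$, $\eps>0$, $N\ge d+c$, and that $\Phi:[0,1]^d\to\R^c$ is smooth. Then there is a constant $C$ with the following property. If $0<\delta<1$ and $w$ is a weight on $\R^N$ supported over $\{(u,v):u\in[0,1]^d,\ |v-\Phi(u)|\le\delta\}$, then
$$
\cE(w)\le C\delta^{-\eps}\sup_S\cE(w|S).
$$
Here $S$ runs over the convex subsets of $[0,1]^d$ on which $\Phi$ is within $C\delta$ of an affine map.
\end{Theorem}

Both theorems will be derived from the following affinely invariant statement, whose proof takes up Sections 3--6.

\begin{Theorem}\label{T3}
Suppose that $2\le n\le5$, $2<q\le2(n+1)/(n-1)$, $\eps>0$ and $0<\delta<1$. Suppose that $P$ is a real polynomial of degree at most $D$ with $|P|\le1$ on $[-1,1]^n$, and that $w$ is a weight on $\R^N$ supported over $\{\xi\in[-1,1]^n:|P(\xi)|\le\delta\}$. Then
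$$
\cE(w)\le C\delta^{-\eps}\sup_R\cE(w|R),
$$
where $R$ runs over the convex subsets of $[-1,1]^n$ on which $|P|\le C\delta$. The constant $C$ depends only on $N,D,q,\eps$.
\end{Theorem}

For a finite set $X\subset\Z^5$, let $\Lambda_q(X)$ be the least constant in $\|F\|_q\le\Lambda_q(X)\|F\|_2$ for trigonometric polynomials $F$ with frequencies in $X$.

\begin{Corollary}\label{Cor}
Suppose that $Q\in\Z[x_1,\dots,x_5]$ is nonzero, $H\ge2$, and $X$ is a set of integer zeros of $Q$ in $[-H,H]^5$. Then for $2<q\le3$,
$$
\Lambda_q(X)\le C_{Q,q,\eps}H^\eps\max_W\Lambda_q(X\cap W),
$$
where $W$ runs over the affine subspaces on which $Q$ vanishes.
\end{Corollary}

We prove Theorem \ref{T3} by rescaling a sequence of counterexamples until it concentrates on one algebraic hypersurface $Z$, but on no thin convex set. The broad--narrow dichotomy of Bourgain and Guth \cite{BG} and the iteration of \cite{BD1,BD3} then reduce us to functions whose local spectra are cylinders in $Z$. The cylinder varies with the position in space.

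Cylinders which cross transversally are treated by a count of pairwise intersections, in the tradition of C\'ordoba and Wolff. The difficulty special to 4-folds is that a whole pencil of lines through a general point can be mutually nontransversal, without lying in a leaf of a fixed foliation. This happens on the quadric of signature $(2,2)$. Such a pencil fills a plane in $Z$, and we regroup the frequencies by these planes. The regrouping needs an estimate by local $L^2$ norms. Trilinear restriction supplies one exactly up to $q=3$.

The case $d\ge5$ is not settled here.

\section{Notation}

Throughout, $q>2$, $p=q/(q-1)$ and $\theta=\frac12-\frac1q$. The \emph{spectrum} of a function is the support of its Fourier transform. A \emph{flat} is an affine subspace.

By duality, $\cE(w)=\sup_G\|G\|_p^{-2}\int|\widehat G|^2w$. Hence $\cE$ is monotone and subadditive, and $\cE(1_X)\le|X|^{2\theta}$ by the Hausdorff--Young inequality. An affine change of variables multiplies $\cE$ by a factor independent of $w$.

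On an $m$-dimensional Euclidean space put $\phi_R(x)=R^{-m}(1+|x|/R)^{-100}$. Convolution along a subspace $L$ is written $*_L$. We use two standard inequalities.

Suppose that the projections to $L$ of the spectra of the $F_i$ have boundedly overlapping $r$-neighborhoods. Then
\begin{equation}\label{orth}
\Big|\sum F_i\Big|^2*_L\phi_{1/r}\lesssim\sum|F_i|^2*_L\phi_{1/r}.
\end{equation}

Suppose that the spectra of the $F_i$ lie in boxes whose doubles have bounded overlap. Then, by interpolation between $L^2$ and $L^\infty$,
\begin{equation}\label{flat}
\Big\|\sum F_i\Big\|_q\lesssim\Big(\sum\|F_i\|_q^p\Big)^{1/p}.
\end{equation}

We use stratification, choice and generic triviality for semialgebraic sets as in \cite{BCR}. A Nash manifold or function is one which is analytic and semialgebraic.

\section{Multilinear estimates}

Call $m$ sets of unit vectors in $\R^m$ \emph{transversal} if $|\det(\zeta_1,\dots,\zeta_m)|\gtrsim1$ whenever one vector is chosen from each set. We need two theorems of Bennett, Carbery and Tao \cite{BCT}. Both hold for every $\eta>0$.

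\emph{Multilinear Kakeya.} Suppose that $Q$ is a cube of side $R^2$. Suppose that $g_1,\dots,g_m$ are nonnegative combinations of indicator functions of $R\times\dots\times R\times R^2$ tubes, with transversal sets of directions. Then
\begin{equation}\label{kak}
\frac1{|Q|}\int_Q\prod_l g_l^{1/(m-1)}\lesssim R^\eta\prod_l\Big(\frac1{|Q|}\int g_l\Big)^{1/(m-1)}.
\end{equation}

\emph{Multilinear restriction.} Suppose that $F_1,\dots,F_m$ have spectra within $O(r)$ of compact hypersurfaces which are bounded in $C^2$ and have transversal sets of normals. Then for $q\le2m/(m-1)$,
\begin{equation}\label{res}
\Big\|\prod_l|F_l|^{1/m}\Big\|_q\lesssim r^{-\eta}\prod_l\big\|(|F_l|^2*\phi_{1/r})^{1/2}\big\|_q^{1/m}.
\end{equation}
This is the usual estimate on cubes of side $1/r$, summed over the cubes.

The next lemma is the iteration of Bourgain and Demeter \cite{BD3}, stopped before any rescaling. It uses no curvature.

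\begin{Lemma}\label{BD}
Suppose that $m\ge2$, $q\le2(m+1)/(m-1)$ and $\eta>0$. Put $J=\lceil(2m+4)/\eta\rceil$, and $r_j=r^{2^j}$ for $0<r<1$. Suppose that $F_1,\dots,F_m\in L^q(\R^m)$ have spectra in a fixed ball, and have successively finer decompositions $F_l=\sum_{\sigma\in\Theta_{lj}}F_\sigma$, $0\le j\le J$, such that:
\begin{enumerate}
\item[1.] The spectra of the $F_\sigma$, $\sigma\in\Theta_{lj}$, lie in boundedly overlapping balls of radius $Cr_j$.
\item[2.] For $j<J$, the spectrum of $F_\sigma$ is within $Cr_j^2$ of a hyperplane with unit normal $\zeta_\sigma$, and the $m$ sets of normals are transversal.
\end{enumerate}
Then
$$
\Big\|\prod_l|F_l|^{1/m}\Big\|_q\lesssim r\sum_{l,j}r_j^{-\eta}\Big(\sum_{\sigma\in\Theta_{lj}}\|F_\sigma\|_q^2\Big)^{1/2}.
$$
\end{Lemma}

\begin{proof}
Put $R_j=1/r_j$. For $\sigma\in\Theta_{lj}$ put $v_\sigma=|F_\sigma|^2*\phi_{R_j}$, and let
$$
u_{lj}=\sum_{\Theta_{lj}}v_\sigma,\qquad
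M_j=\Big\|\prod_lu_{lj}^{1/2m}\Big\|_q,\qquad
D_j=\max_l\Big(\sum_{\Theta_{lj}}\|F_\sigma\|_q^2\Big)^{1/2}.
$$
Define $t$ by $1/t=1/4+1/(2q)$. The hypothesis on $q$ says that $q/m\le t/(m-1)$.

Fix $j<J$ and a cube $Q$ of side $R_{j+1}$, with center $x_Q$. Write $\|F\|_{t,Q}^t=(|F|^t*\phi_{R_{j+1}})(x_Q)$ and $c_\sigma=\|F_\sigma\|_{t,Q}^2$. By the uncertainty principle and Jensen's inequality, $v_\sigma^{t/2}$ is dominated on $Q$ by a nonnegative combination of indicator functions of $R_j\times\dots\times R_j\times R_j^2$ tubes parallel to $\zeta_\sigma$, whose integral is $O(|Q|c_\sigma^{t/2})$. Jensen's inequality also gives
$$
u_{lj}^{t/2}\le\Big(\sum c_\sigma\Big)^{t/2-1}\sum c_\sigma^{1-t/2}v_\sigma^{t/2}.
$$
Thus (\ref{kak}) implies
$$
\frac1{|Q|}\int_Q\prod_lu_{lj}^{q/2m}\lesssim R_j^{q\eta/4}\prod_l\Big(\sum_{\Theta_{lj}}c_\sigma\Big)^{q/2m}.
$$
By H\"older's inequality and (\ref{orth}),
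$$
\sum_{\Theta_{lj}}c_\sigma\lesssim\big(\inf_Qu_{l,j+1}\big)^{1/2}\Big(\sum_{\Theta_{lj}}\|F_\sigma\|_{q,Q}^2\Big)^{1/2}.
$$
Summing over $Q$, with the inequalities of H\"older and Minkowski, gives
$$
M_j\lesssim r_j^{-\eta/4}M_{j+1}^{1/2}D_j^{1/2}.
$$
Let $D_*=\max_jr_j^{-\eta}D_j$. Since $M_J\lesssim D_J$, iteration gives $M_0\lesssim r^{J\eta/4}D_*$. Finally $|F_l|^2\lesssim r^{-m}u_{l0}$, and $J\eta/4-m/2\ge1$.
\end{proof}

For a subspace $V\subset\R^n$, put
$$
S_r(F)=\big\|(|F|^2*_{V^\perp}\phi_{1/r})^{1/2}\big\|_q\lesssim\|F\|_q.
$$
Suppose that the projections to $V^\perp$ of the spectra of the $F_i$ have boundedly overlapping $r$-neighborhoods. Then (\ref{orth}) gives
\begin{equation}\label{group}
S_r\Big(\sum F_i\Big)\lesssim\Big(\sum\|F_i\|_q^2\Big)^{1/2}.
\end{equation}
The spectra need not be convex here.

\begin{Lemma}\label{SQ}
Suppose that $L\subset V^\perp$ has dimension $m$, and that either $m=1$ or $q\le2m/(m-1)$. Suppose that $Y_1,\dots,Y_m\subset V^\perp$ project in a bi-Lipschitz way into hypersurfaces of $L$ as in (\ref{res}); for $m=1$ these are points. If $F_l$ has compact spectrum within $O(r)$ of $Y_l+V$, then for every $\eta>0$,
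$$
\Big\|\prod_l|F_l|^{1/m}\Big\|_q\lesssim r^{-\eta}\prod_lS_r(F_l)^{1/m}.
$$
\end{Lemma}

\begin{proof}
Apply (\ref{res}) on each translate of $L$, and integrate using H\"older's inequality. For $m=1$, (\ref{res}) is the uncertainty principle.

It remains to compare averages along $L$ with averages along $V^\perp$. Write $F_l=\sum_\Delta F_\Delta$, using a smooth partition of unity on $V^\perp$ by lattice translates of one bump of width $r$. By the bi-Lipschitz hypothesis and (\ref{orth}),
$$
|F_l|^2*_L\phi_{1/r}\lesssim\sum_\Delta|F_\Delta|^2*_L\phi_{1/r}.
$$
Parseval's identity for Fourier series gives $\sum_\Delta|F_\Delta|^2\lesssim|F_l|^2*_{V^\perp}\phi_{1/r}$. Now take $L^{q/2}$ norms.
\end{proof}

\section{Flats and projections}

In this section $Z=\{P=0\}\subset\R^{d+1}$, where $P\ne0$ has degree at most $D$ and $d\le4$. We work near a point where $Z$ is the graph of a Nash function $\varphi$ whose Hessian $h_u$ has constant rank $\rho$. Points and tangent vectors of the graph are identified with their first $d$ coordinates.

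Put $\nn(u)=(-\nabla\varphi(u),1)$ and $G_u=\ker h_u$. The direction space of a flat in $Z$ through $u$ is isotropic for $h_u$. If $\rho\ge3$, isotropic subspaces have dimension at most $2$.

A \emph{flat foliation} is an analytic foliation of the graph by open pieces of flats. It is classical that $G$ defines one \cite{HN}. Its leaves are the level sets of $\nabla\varphi$.

\begin{Lemma}\label{fol}
Suppose that $\rho\le2$. Then near every point outside a semialgebraic set of dimension less than $d$, there are finitely many flat foliations such that each flat in $Z$ through $u$ is tangent at $u$ to one of them.
\end{Lemma}

\begin{proof}
Let $C_u$ be the cone of directions of lines in $Z$ through $u$. We first show that for general $u$ it is a finite union of subspaces.

If $h_u$ is semidefinite, then $C_u=G_u$. Otherwise $C_u$ lies in the union of the two isotropic hyperplanes of $\R^d$. Let $\Pi_u$ be one of them. The intersection of $C_u$ with a plane is either the plane or at most $D$ lines. We may therefore assume that $\dim\Pi_u=3$.

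Write $G_u=\ker\alpha$, where $\alpha$ is linear on $\Pi_u$. Since $\nabla\varphi$ is constant along the leaves of $G$, we have $D^3\varphi(g,g,\cdot)=0$ for $g\in G_u$. Hence the cubic form $D^3\varphi$ restricts to $\alpha^2\beta$ on $\Pi_u$, with $\beta$ linear. If $\beta\ne0$, then $C_u\cap\Pi_u$ lies in two planes, and we are done.

Suppose that $\beta=0$ on an open set. Take vector fields $v,v'$ in $\Pi$ with $v'\notin G$. Differentiating $h(v',v')=0$ along $v$ gives $h(D_vv',v')=0$. The $h$-orthogonal space of $v'$ is $\Pi$, so $D_vv'\in\Pi$. Thus $\Pi$ is integrable with affine leaves, and $\varphi$ is affine on these leaves. So $\Pi_u\subset C_u$.

Near a general point, the maximal subspaces $W_i(u)$ of $C_u$ have constant number and dimensions, and vary analytically. If $u'\in u+W_i(u)$ is close to $u$, then $W_i(u)\subset C_{u'}$. By continuity and maximality, $W_i(u)=W_i(u')$. Hence each $W_i$ defines a flat foliation.
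\end{proof}

\begin{Lemma}\label{proj}
Suppose that $Y\subset\R^n$ is a connected Nash manifold of dimension $y<n$. Let $V=\bigcap_{\xi\in Y}T_\xi Y$ and $m=y-\dim V+1$. Then there is an $m$-dimensional subspace $L\subset V^\perp$ with the following property. Near a general point, the projection to $L$ embeds $Y/V$ as a hypersurface, and the normals of this hypersurface on any open subset span $L$.
\end{Lemma}

\begin{proof}
The manifold $Y$ is locally invariant under $V$. If $m=1$, any line in $V^\perp$ will do. Otherwise, replace $Y$ by $Y/V$ and $\R^n$ by its affine span.

Let $\mathcal N$ be the projectivized conormal bundle of the smooth locus of the complex Zariski closure of $Y$. It is irreducible. Its image in $\mathbb P^{n-1}$ lies in no hyperplane, because now $V=0$.

Take a general real subspace $L$ of dimension $m$. Every fiber of $\mathcal N$ meets $\mathbb P(L)$. A general fiber meets it in one point, which is the normal to the projection of $Y$. If the image of $\mathcal N$ met $\mathbb P(L)$ in a finite set, this normal would be locally constant, and $Y$ would lie in a hyperplane.

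So the intersection has positive dimension. By Bertini's theorems, its closure is irreducible and spans $\mathbb P(L)$, and its preimage in $\mathcal N$ is irreducible of dimension $m-1$ (see \cite[Proposition 18.10]{H} and \cite[Theorem 3.3.1]{L}). The normals over an open subset of $Y$ are Zariski dense in this preimage. Hence they span $L$.
\end{proof}

\section{The limit hypersurface}

We now begin the proof of Theorem \ref{T3}, by induction on $n$. Put $d=n-1$. Section 7 shows that Theorem \ref{T3} in $d'+1$ variables implies Theorem \ref{T2} in dimension $d'$. We may therefore use Theorem \ref{T2} in dimensions $d'<d$. It is trivial for $d'=0$.

Assume that $\cE(w)>0$. Choose a convex body $R\subset[-1,1]^n$ for which
$$
\cE(w|R)\big/(\delta+\sup\nolimits_R|P|)^\eps
$$
is at least half its supremum. It suffices to prove that $\sup_R|P|\le C\delta$.

Suppose that no such $C$ exists, and take a sequence of examples with $\delta_k:=\delta/\sup_R|P|\to0$. By John's theorem, after an affine change of variables $R$ lies in the unit ball and contains a ball of radius $1/n$. Let $P_k=P/\sup_R|P|$. Let $w_k$ be the multiple of $w|R$ with $\cE(w_k)=1$.

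Along a subsequence, $P_k$ converges to a nonzero polynomial, which we again call $P$. The supports of the $w_k$ accumulate over a compact part of $Z=\{P=0\}$. For $X\subset\R^n$, put
$$
\kappa(X)=\limsup_k\cE(w_k|X)\le1.
$$
This set function is monotone and subadditive. The choice of $R$ gives
\begin{equation}\label{thin}
\kappa(X)\lesssim r^\eps\quad\text{if $X$ is convex and lies within distance $r$ of $Z$.}
\end{equation}

Call a compact set \emph{negligible} if it has neighborhoods with arbitrarily small $\kappa$. We will show that every compact subset of $Z$ is negligible. This contradicts $\cE(w_k)=1$.

\begin{Lemma}\label{low}
A compact semialgebraic subset of $Z$ of dimension less than $d$ is negligible. So is a compact smooth piece of $Z$ which has a constant nonzero tangent vector.
\end{Lemma}

\begin{proof}
First consider a smooth graph in $Z$ over a cube of dimension less than $d$. Apply Theorem \ref{T2}, with exponent $\eps/2$, to the restrictions of the $w_k$ to its vertical $r$-neighborhood. Each resulting piece lies in a convex set within $O(r)$ of $Z$. By (\ref{thin}), the neighborhood has $\kappa\lesssim r^{\eps/2}$.

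The first assertion follows by induction on dimension. Remove a neighborhood with small $\kappa$ of the lower strata, and cover the rest by the interiors of finitely many such graphs.

For the second assertion, the piece is locally the product of a line and a graph of dimension $d-1$. The same argument applies, with the line as one of the free variables in Theorem \ref{T2}.
\end{proof}

It now suffices to show that $\kappa$ vanishes on a neighborhood of a general point of $Z$. We are then in the situation of Section 4, and we may assume the conclusion of Lemma \ref{fol} if $\rho\le2$. We may also assume that no nonzero vector is tangent everywhere.

Let $U\subset\R^d$ be a small half open cube centered at this point, such that all the data are defined on a much larger concentric cube. Choose a compact interval $I$, containing $\varphi(\overline U)$ in its interior, such that $Z\cap(\overline U\times I)$ is the graph. For $A\subset U$ write $\kappa(A)=\kappa(A\times I)$. We must prove that $\kappa(U)=0$.

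For a unit vector $e$, the set $\{\nn\cdot e=0\}$ has dimension less than $d$. Lemma \ref{low} and compactness of the sphere give
\begin{equation}\label{shadow}
\gamma(\nu):=\sup_{|e|=1}\kappa\big(\{u\in U:|\nn(u)\cdot e|\le\nu\}\big)\to0\qquad(\nu\to0).
\end{equation}

An \emph{$r$-cube} is a half open dyadic subcube of $U$ of side $r$. From now on, $A$ denotes a finite union of such cubes.

Suppose that a flat foliation is given by the fibers of a submersion $g$. Group the $r$-cubes according to which cube of an $r$-grid contains the value of $g$ at their center. The unions of the groups are the \emph{$r$-plates} of the foliation. They partition $U$. They lie in boxes of thickness $O(r)$ around leaves, and the doubles of these boxes have bounded overlap. Thus (\ref{flat}) applies to plates. By (\ref{thin}),
\begin{equation}\label{cap}
\kappa(\tau)\lesssim r^\eps\quad\text{for every $r$-cube or $r$-plate $\tau$.}
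\end{equation}

Suppose that $\kappa(U)>0$. Pass to a subsequence, and choose $f_k$ with $\int|f_k|^2w_k=1$ such that the $L^q$ norms of $(f_k\,w_k|(U\times I))^\vee$ are bounded below. We may assume that
$$
\mu(A)=\lim_k\int|f_k|^2\,w_k|(A\times I)
$$
exists for each of the countably many sets $A$. Then $\mu$ is finitely additive and $\mu(U)\le1$.

\begin{Definition}
A \emph{system} is a family of functions $F_{k,b,A}$ on $\R^n$, additive in $A$, where $b$ runs over a measure space depending on $k$. The spectrum of $F_{k,b,A}$ must lie within $o(1)$ of the graph over $A$ as $k\to\infty$, uniformly in $b$ and $A$. We also require that
\begin{equation}\label{apriori}
\|F_A\|:=\limsup_k\Big(\int\|F_{k,b,A}\|_q^q\,db\Big)^{1/q}\lesssim\big(\kappa(A)\mu(A)\big)^{1/2}.
\end{equation}
The system is \emph{null} if $\|F_A\|=0$ for every $A$.
\end{Definition}

The functions $x\mapsto(f_k\,w_k|(A\times I))^\vee(x,b)$, with $b\in\R^{N-n}$, form a system which is not null. We will obtain a contradiction by showing that every system is null.

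If the sets $A_i$ are disjoint, Minkowski's inequality and (\ref{apriori}) give
\begin{equation}\label{l2}
\limsup_k\Big(\int\Big(\sum_i\|F_{k,b,A_i}\|_q^2\Big)^{q/2}db\Big)^{1/q}\lesssim\max_i\kappa(A_i)^{1/2}.
\end{equation}

\begin{Definition}
Suppose that $T$ is a compact semialgebraic set and that $\cY\subset T\times\overline U$ is closed. A system is \emph{supported in $\cY$} if it has measurable labels $t(k,b)\in T$ with the following property. Suppose that $T'\subset T$ is closed, that $\sigma$ is a dyadic cube, and that $(T'\times\overline\sigma)\cap\cY=\emptyset$. Then the restricted system $1_{\{t(k,b)\in T'\}}F_{k,b,A\cap\sigma}$ is null.
\end{Definition}

By compactness, it is enough to check this near each point outside $\cY$.

A system supported in $\cY$ can be \emph{trimmed at scale $s$}. For each label $t$, discard the $s$-cubes $\sigma$ for which $\{t\}\times\sigma$ is at distance more than $s$ from $\cY$. The discarded part is null.

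Suppose that $\zeta:T\times\overline U\to\R^n$ is Lipschitz. Call $(T',\sigma_1,\dots,\sigma_m)$ \emph{transversal} if $T'$ is closed and $\zeta(t,u_1),\dots,\zeta(t,u_m)$ are linearly independent for all $t\in T'$ and $u_l\in\overline\sigma_l$. The \emph{multilinear norm} of this tuple is
$$
\limsup_k\ \sup_{x_1,\dots,x_m}\Big(\int_{t(k,b)\in T'}\Big\|\prod_l|F_{k,b,\sigma_l}(\cdot+x_l)|^{1/m}\Big\|_q^q\,db\Big)^{1/q}.
$$
Trimming does not change it.

The following is a limiting form of the dichotomy of \cite{BG}.

\begin{Lemma}\label{BG}
Suppose that $F$ is supported in $\cY$, and that the multilinear norms of all transversal tuples vanish. Then there is a system $F'$, with $\|F'_A\|\approx\|F_A\|$ for all $A$, which is supported in
$$
\{(t,E,u):(t,u)\in\cY,\ E\in{\rm Gr}(m-1,\R^n),\ \zeta(t,u)\in E\}.
$$
\end{Lemma}

\begin{proof}
Fix a Schwartz function $\omega$ with spectrum in the unit ball, such that $|\omega|\ge1$ on the unit cube. Let $1/K$ be a dyadic scale. Tile $\R^n$ by cubes $B$ of side $K$, and let $\omega_B$ be the corresponding rescalings of $\omega$. Then $\sum_B|\omega_B|^q\approx1$.

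Let $a(k,b,B)=\max_\sigma\|\omega_BF_{k,b,\sigma}\|_q$, the maximum being over the $1/K$-cubes. By (\ref{l2}),
$$
\limsup_k\int\sum_Ba^q\,db\lesssim1,
$$
uniformly in $K$. Call $\sigma$ \emph{active} for $(k,b,B)$ if $\|\omega_BF_{k,b,\sigma}\|_q\ge K^{-d-1}a$.

Cover $T$ by finitely many closed sets $T'$ of diameter at most $1/K$. Call $(k,b,B)$ \emph{broad} if some $m$ active cubes, together with a set $T'$ containing $t(k,b)$, form a transversal tuple. If it is not broad, then the vectors $\zeta(t(k,b),u)$, with $u$ in an active cube, lie within $O(1/K)$ of a subspace $E$ of dimension $m-1$. To see this, choose vectors successively, each as far as possible from the span of the previous ones.

Nikolskii's inequality for functions with bounded spectrum gives $\|\omega_BF_{k,b,\sigma}\|_q\lesssim\|\omega_BF_{k,b,\sigma}\|_{q/m}$. We also have
$$
\sum_B\prod_l|\omega_B(x_l)|^{q/m}\le C_K\prod_{l\ge2}(1+|x_l-x_1|)^{-n-1}.
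$$
Since the multilinear norms vanish, it follows that for fixed $K$ the broad triples contribute $o(1)$ to $\int\sum_Ba^q\,db$.

Now let $K=K_k\to\infty$ so slowly that $\int\sum_Ba^q\,db$ stays bounded, and the broad contribution is $o(K_k^{-dq})$. Put $F'_{k,(b,B),A}=\omega_BF_{k,b,A}$. Give it the label $(t(k,b),E)$, with $E$ arbitrary in the broad case.

The broad part of $F'$ is null. In the remaining part, a set of labels and a cube which avoid the displayed closed set involve no active cubes when $k$ is large. Any sum of inactive pieces has norm $O(a/K_k)$. This proves the assertion about the support.
\end{proof}

\section{Vanishing of systems}

In this section we prove the following proposition. Taking $T$ to be a point and $\cY=T\times\overline U$ completes the proof of Theorem \ref{T3}.

\begin{Proposition}\label{main}
Suppose that $\cY\subset T\times\overline U$ is compact and semialgebraic. Then every system supported in $\cY$ is null.
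\end{Proposition}

We regard the fibers $Y_t$ of $\cY$ as subsets of $Z$. The proof is by induction on their largest dimension $y$, and for fixed $y$ on the dimension of the projection of $\cY$ to $T$.

If $y=0$, then after trimming at scale $r$ each label retains $O(1)$ cubes, locally uniformly over general labels. By (\ref{cap}) and (\ref{l2}), the norm there is $O(r^{\eps/2})$. The remaining labels are removed by the second induction, as in the next paragraph. So assume that $y\ge1$.

We may take $T$ to be the projection of $\cY$, by moving each label to a nearest point of it. Stratify $T$ and $\cY$, and apply Lemma \ref{proj} with semialgebraic choice. We obtain an open set $T^\circ\subset T$ whose complement has smaller dimension, and a closed subfamily $\cY'$ over $T^\circ$ whose fibers have dimension less than $y$. Near each point of $\cY\setminus\cY'$ over $T^\circ$, the following hold.
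\begin{enumerate}
\item[1.] The $Y_t$ are connected Nash manifolds of dimension $y$. They depend analytically on $t$, as do the subspaces $V_t$ and $L_t$ of Lemma \ref{proj}.
\item[2.] The projection to $L_t$ embeds $Y_t/V_t$, with uniform bi-Lipschitz bounds. The unit normal $\zeta(t,u)$ of the image is Nash, and spans $L_t$ on each open subset of $Y_t$.
\item[3.] Consider the foliation $G$, or one of the foliations of Lemma \ref{fol}. Then $V_t$ is tangent to it either at all points of all $Y_t$, or at none.
\end{enumerate}
It suffices to show that the system is null near each such point. Indeed, over a compact semialgebraic subset of $T^\circ$ it is then supported in $\cY'$, and so is null by induction on $y$. It is then supported over $T\setminus T^\circ$, and so is null by the second induction.

Restrict the system to a small product $T_0\times\overline\sigma_0$ inside such a neighborhood, and extend $\zeta$ to a Lipschitz map. Put $j=\dim V_t$ and $m=y-j+1$. By property 2, the set in Lemma \ref{BG} has fibers of dimension less than $y$. So it suffices to prove that the multilinear norm of a given transversal tuple $(T',\sigma_1,\dots,\sigma_m)$ is zero.

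Constants may now depend on this tuple. We always trim at a scale finer than all other scales in use. The translations $x_l$ do not affect any of the estimates, and we omit them.

\vskip .1truein
\noindent{\bf Case 1.} Suppose that $j=0$.

Then $2\le m\le n$, so $q\le2(m+1)/(m-1)$. Apply Lemma \ref{BD} on each translate of $L_t$, with $\eta=\eps/2$ and with the decompositions into dyadic cubes of side comparable to $r^{2^i}$. Its hypotheses follow from property 2. Integrate over the translates and over $b$, using Minkowski's inequality.

By (\ref{cap}) and (\ref{l2}), the multilinear norm is $O(r)$. Since $r$ is arbitrary, it is zero.

\vskip .1truein
In the remaining cases $j\ge1$. The flats parallel to $V_t$ through points of $Y_t$ lie in $Z$. Also $Y_t\subset\{\nn\perp V_t\}$, so $y\le d-1$ and $m\le d-1$. Since $d\le4$, it follows that $m=1$ or
$$
q\le\frac{2(d+2)}d\le\frac{2m}{m-1}.
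$$
Thus Lemma \ref{SQ} applies, with $V=V_t$ and $L=L_t$. We extend $S_r$ to systems by taking the $L^q$ norm in $b$ and the upper limit in $k$, as in (\ref{apriori}).

\vskip .1truein
\noindent{\bf Case 2.} Suppose that $V_t$ is tangent, along $Y_t$, to one of the foliations in property 3.

The defining submersion $g$ is constant along the $V_t$ directions in $Y_t$. Consider the parts of the $r$-plates which lie near $Y_t$. Their projections to $V_t^\perp$ therefore have boundedly overlapping $r$-neighborhoods.

By (\ref{group}), (\ref{cap}) and (\ref{l2}), we have $S_r(F_{\sigma_l})\lesssim r^{\eps/2}$. Lemma \ref{SQ} with $\eta=\eps/4$ shows that the multilinear norm is zero.

\vskip .1truein
\noindent{\bf Case 3.} Suppose that $j\ge1$ and that Case 2 does not hold.

By Lemma \ref{fol}, $\rho\ge3$. One of the following holds.
\begin{enumerate}
\item[(a)] $j=1$, and the line $V_t$ is bounded away from $G_u$.
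\item[(b)] $j=2$, $d=\rho=4$, and $h_u$ has signature $(2,2)$.
\item[(c)] $j=2$, $d=4$, $\rho=3$, and $G_u\subset V_t$ along $Y_t$.
\end{enumerate}
We choose small numbers $\nu$ and $\eta$, a large number $\lambda$, and a small dyadic scale $r$, in this order.

\vskip .1truein
\emph{Blocks.} A \emph{cap} is an $r$-cube in (a) and (b), and an $r$-plate of $G$ in (c). The \emph{caps of $t$} are those within $O(r)$ of $Y_t$. Each of them lies within $O(r)$ of a flat in $Z$ parallel to $V_t$.

Partition the caps of $t$ into \emph{blocks}, according to the cube of an $r$-grid in $V_t^\perp$ which contains the projection of such a flat. Then (\ref{group}) applies to the blocks.

In (a), put $[t,t']_u=|h_u(e,e')|$, where $e$ and $e'$ are unit vectors spanning $V_t$ and $V_{t'}$. In (b) and (c), put $[t,t']_u={\rm dist}(V_t,V_{t'})$. We claim:
\begin{equation}\label{cross}
\parbox{0.8\textwidth}{A block of $t$ contains $O_\eta(1)$ caps which are also caps of $t'$ and which contain a point $u$ with $[t,t']_u\ge\eta$.}
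\end{equation}

The block lies near a flat $u_0+V_t$. Let $V^0=V_t$ in (a) and (b), and let $V^0$ be the orthogonal complement of $G_{u_0}$ in $V_t$ in (c). Consider the map
$$
V^0\ni v\longmapsto\nn(u_0+v)|_{V_{t'}}.
$$
It is $O(r)$ at the caps in question, and its derivative is the pairing $-h$ of $V^0$ with $V_{t'}$.

This derivative is injective at those caps, with a lower bound depending only on $\eta$. In (a) this is the hypothesis. In (b), the two isotropic planes are close to each other, so they belong to the same ruling; distinct planes of one ruling are complementary, and pair nondegenerately. In (c), distinct isotropic lines of a nondegenerate ternary form are not orthogonal. The errors of size $O(r)$ are harmless for small $r$.

The map is bounded in $C^2$. So the relevant $v$ lie in $O_\eta(1)$ balls of radius $r$, which proves (\ref{cross}).

\vskip .1truein
\emph{Heavy sets.} Put $\tilde\mu(\tau)=\mu(\tau)+r^d$ for a cap $\tau$, and extend $\tilde\mu$ additively. Its total mass is $O(1)$, and its values on caps lie in $O(\log(1/r))$ dyadic ranges.

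A set $\cT$ of caps of $t$ has \emph{type} $(\mu_0,\ell,z)$, with $\mu_0$ and $z$ dyadic, if the following hold. All its caps have $\tilde\mu(\tau)\in[\mu_0,2\mu_0)$. It meets exactly $\ell$ blocks, and contains between $z$ and $2z$ caps of each of them. Call $\cT$ \emph{heavy} if $\ell z^2\mu_0\ge\lambda$.

Partition the Grassmannian into \emph{coarse classes} $c$ of diameter at most $\nu$, such that every ball of radius $\nu$ meets $O(1)$ classes. Partition $T'$ into finitely many \emph{fine classes} $T_i$, with representatives $t_i$, such that $V_t$ lies in a single coarse class for $t\in T_i$. Take the fine classes of diameter at most $\eta$, and so small that $[t,t']_u$ varies by less than $\eta$ on each $T_i\times T_{i'}$.

For each $i$, choose a maximal family of disjoint heavy sets with labels in $T_i$. Let $E_i\subset U$ be the union of their caps.

Let $O$ be the union, over all $i$ and $i'$, of the caps in $E_i\cap E_{i'}$ which contain a point $u$ with $[t_i,t_{i'}]_u\ge2\eta$. Suppose that chosen heavy sets $\cT$ and $\cT'$, for $i$ and $i'$, share such a cap. Their types are then $(\mu_0,\ell,z)$ and $(\mu_0,\ell',z')$, with the same $\mu_0$. By (\ref{cross}) they share $O_\eta(\min(\ell,\ell'))$ such caps. These caps have total mass $O_\eta(\mu_0\sqrt{\ell\ell'})$. On the other hand,
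$$
\tilde\mu(\cT)\tilde\mu(\cT')\ge\ell z\,\ell'z'\mu_0^2\ge\lambda\,\mu_0\sqrt{\ell\ell'}.
$$
Summing over $\cT$, $\cT'$, $i$ and $i'$ gives $\mu(O)\le C_{\nu,\eta}/\lambda$. We choose $\lambda$, independently of $r$, so that
\begin{equation}\label{O}
\mu(O)\le\nu.
\end{equation}

\vskip .1truein
\emph{Simple and planar caps.} For a cap $\tau$ outside $O$, let
$$
\mathcal V(\tau)=\{V_{t_i}:\tau\subset E_i\}.
$$
Call $\tau$ \emph{simple} if $\mathcal V(\tau)$ is covered by $D$ balls of radius $\nu$. In (b) and (c), every cap outside $O$ is simple once $2\eta<\nu$.

In (a), we claim that for small $\eta$ and $r$ every other cap outside $O$ is \emph{planar}. This means that there is a plane $W\subset Z$, through a point of the graph within $\nu$ of $\tau$, such that all members of $\mathcal V(\tau)$ are within $\nu$ of being parallel to $W$.

Suppose not, and let $\eta,r\to0$ along a sequence of exceptions. We may assume that the caps converge to a point $u$, and that the sets $\mathcal V(\tau)$ converge in the Hausdorff metric. The limit consists of directions of lines in $Z$ through $u$ which are pairwise orthogonal for $h_u$. They span an isotropic subspace, which has dimension at most $2$. Either there are at most $D$ of them, or $P$ vanishes on the plane through $u$ which they span. In both cases we have a contradiction.

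Choose a maximal $\nu$-separated set of planes in $Z$ which meet the graph over $\overline U$. Assign each planar cap which is not simple to a member of this set within $\nu$ of its plane. Let $A_W$ be the union of the caps assigned to $W$. The sets $A_W$ are disjoint, and by (\ref{thin}),
\begin{equation}\label{AW}
\kappa(A_W)\lesssim\nu^\eps.
\end{equation}

For a coarse class $c$, define two sets.
\begin{itemize}
\item $X_c$ is the union of the simple caps $\tau$ such that $\mathcal V(\tau)$ meets $c$.
\item $X'_c$ is the union of the $A_W$ such that $W$ is within $C\nu$ of being parallel to a member of $c$. It is empty in (b) and (c).
\end{itemize}
If $t\in T_i$ and $V_t\in c$, then $E_i\subset O\cup X_c\cup X'_c$, and these three sets are disjoint. For such a label, decompose
$$
F_{\sigma_l}=F_l^{\rm s}+F_l^{\rm p}+F_l^{\rm r}
$$
by intersecting $\sigma_l$ with $O\cup X_c$, with $X'_c$, and with the rest of $U$. The norms of all three parts are bounded independently of $r$, since the number of coarse classes is independent of $r$.

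\vskip .1truein
\emph{The first part.} Each cap lies in $O(1)$ of the sets $X_c$. On $X_c$ we have $|\nn\cdot e|\lesssim\nu$, where $e$ is a unit vector in a member of $c$. Hence (\ref{shadow}), (\ref{apriori}) and (\ref{O}) give
\begin{equation}\label{Fs}
\|F_l^{\rm s}\|\lesssim\nu^{1/2}+\Big(\sum_c\big(\gamma(C\nu)\mu(X_c)\big)^{q/2}\Big)^{1/q}\lesssim\nu^{1/2}+\gamma(C\nu)^{1/2}.
\end{equation}

\vskip .1truein
\emph{The planar part.} Fix $t$. Consider the parts near $Y_t$ of the sets $A_W\subset X'_c$. We check that their projections to $V_t^\perp$ have boundedly overlapping $\nu$-neighborhoods.

A point of overlap determines, up to $O(\nu)$, a line in $Y_t$ parallel to $V_t$. Each plane $W$ involved contains a line within $O(\nu)$ of this line.

If $h_u$ has signature $(2,2)$, an isotropic line lies in exactly two isotropic planes. If $\rho=3$ and $d=4$, an isotropic line other than $G_u$ lies in exactly one, its sum with $G_u$. In both cases the planes are locally Lipschitz functions of the point and the line; in the second case we use that $V_t$ is bounded away from $G_u$. In all other cases there are no isotropic planes.

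So only $O(1)$ of the $\nu$-separated planes $W$ are involved. Now (\ref{group}), (\ref{l2}) and (\ref{AW}) give
\begin{equation}\label{Fp}
S_\nu(F_l^{\rm p})\lesssim\nu^{\eps/2}.
\end{equation}

\vskip .1truein
\emph{The remainder.} For $t\in T_i$, the remaining caps of $t$ avoid $E_i$. Sort them by the dyadic size of $\tilde\mu$, and then by the number of such caps in their block. This gives $O(\log^2(1/r))$ sets $\cT$, each of some type $(\mu_0,\ell,z)$. None of them is heavy, by maximality.

By (\ref{group}), (\ref{flat}) and H\"older's inequality,
$$
S_r\Big(\sum_{\tau\in\cT}F_{k,b,\sigma_l\cap\tau}\Big)
\lesssim(\ell z^2)^\theta\Big(\sum_{\tau\in\cT}\|F_{k,b,\sigma_l\cap\tau}\|_q^q\Big)^{1/q}.
$$
Since $\ell z^2<\lambda/\mu_0$ and $\theta q=q/2-1$, the right side is at most a constant times
$$
\lambda^\theta\Big(\sum_{\tau}\tilde\mu(\tau)^{1-q/2}\|F_{k,b,\sigma_l\cap\tau}\|_q^q\Big)^{1/q},
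$$
where the sum is now over all caps. Integrate over $b$, and use (\ref{apriori}) and (\ref{cap}). We obtain
\begin{equation}\label{Fr}
S_r(F_l^{\rm r})\lesssim\lambda^\theta r^{\eps/2}\log^2(1/r).
\end{equation}

\vskip .1truein
\emph{Conclusion.} Expand the multilinear norm into $3^m$ terms. We use Lemma \ref{SQ} with loss exponent $\eps/(4m)$.
\begin{itemize}
\item Suppose that a term has a factor $F_l^{\rm r}$. Apply the lemma at scale $r$. By (\ref{Fr}), the term tends to $0$ as $r\to0$ with $\nu,\eta,\lambda$ fixed.
\item Suppose that a term has no such factor, but has a factor $F_l^{\rm p}$. Apply the lemma at scale $\nu$. By (\ref{Fs}) and (\ref{Fp}), the term is $O(\nu^{\eps/(4m)})$.
\item The last term has only factors $F_l^{\rm s}$. By H\"older's inequality and (\ref{Fs}), it is $O(\nu^{1/2}+\gamma(C\nu)^{1/2})$.
\end{itemize}
Let $r\to0$ and then $\nu\to0$. The multilinear norm is zero. This proves Proposition \ref{main} and Theorem \ref{T3}. \qed

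\section{Square root cancellation}

It remains to derive Theorems \ref{T2} and \ref{T1} and Corollary \ref{Cor}.

\vskip .1truein
\noindent{\bf Proof of Theorem \ref{T2}.}
We use Theorem \ref{T3} only for $n=d+1$. Cut $[0,1]^d$ into cubes of side about $\delta^\eps$. By subadditivity this costs a factor $O(\delta^{-d\eps})$. On each cube, replace $\Phi$ by its Taylor polynomial of degree $\lceil1/\eps\rceil$. The error is $O(\delta)$.

For each component $\Phi_i$ in turn, apply Theorem \ref{T3} to $P(u,v_i)=v_i-\Phi_i(u)$, normalized by a constant dilation. The other coordinates are free variables. We obtain a convex set $R_i$ on which $|v_i-\Phi_i(u)|\lesssim\delta$. We may assume that $R_i$ is a convex body. Let $S_i$ be its projection to $\R^d$.

Take a simplex of largest volume in $S_i$. By convexity of $R_i$, the polynomial $\Phi_i$ is within $O(\delta)$ of its affine interpolant on this simplex. The set $S_i$ lies in a bounded dilate of the simplex. Since the degree is bounded, the same estimate holds on $S_i$.

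Take $S=[0,1]^d\cap\bigcap_iS_i$, and rename $\eps$. \qed

\vskip .1truein
\noindent{\bf Proof of Theorem \ref{T1}.}
By H\"older's inequality we may assume that $q>2$. For every $u\in[0,1]^d$ and unit vector $v$, some derivative $\partial_v^i\Phi(u)$ with $i\ge2$ is nonzero, because $M$ is analytic and contains no segment. By compactness there is an integer $k$ such that $\sum_{i=2}^k|\partial_v^i\Phi(u)|\gtrsim1$ uniformly.

By Taylor's formula, a segment on which $\Phi$ is within $O(\delta^k)$ of an affine map has length $O(\delta)$.

Let $B$ have radius $R\ge\delta^{-k}$; by modulating the coefficients, we may center it at the origin. Put $N=d+c$. Let $w$ be the indicator function of the union of the balls of radius $c_0/R$ about the points $(u,\Phi(u))$, $u\in\Lambda$, where $c_0$ is a small constant.

Apply Theorem \ref{T2} at scale $\delta^k$, on a slightly larger cube. Each set $S$ involves $O(1)$ of these balls. Hence
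$$
\cE(w)\lesssim\delta^{-k\eps}R^{-2N\theta}.
$$
Multiply the exponential sum by $\omega(x/R)$, where $\omega$ is a Schwartz function with spectrum in the ball of radius $c_0$ and $|\omega|\ge1$ on the unit ball. The product has spectrum in the support of $w$, and $L^2$ norm $O(R^{N/2}\|a\|_2)$. Its $L^q$ norm is therefore $O(\delta^{-k\eps/2}R^{N/q}\|a\|_2)$. This is (\ref{sqrt}). \qed

\vskip .1truein
\noindent{\bf Proof of Corollary \ref{Cor}.}
For $0<s<1/4$, let $w_X$ be the indicator function of the $s$-neighborhood of $X$. We first show that
$$
\cE(w_X)\approx s^{10\theta}\Lambda_q(X)^2.
$$
The lower bound follows by multiplying a trigonometric polynomial by $\omega(sx)$.

For the upper bound, write a function with spectrum in this neighborhood as $F(x)=G(x,x)$, where
$$
G(x,x')=\sum_{\xi\in X}F_\xi(x')e^{2\pi i\xi\cdot x}
$$
and each $F_\xi$ has spectrum in the ball of radius $s$. The Plancherel--P\'olya sampling inequality in $x'$ bounds $\|F\|_q$ by a constant times the norm of $G$ in $L^q([0,1]^5\times\R^5)$. This norm is at most $\Lambda_q(X)(\sum\|F_\xi\|_q^2)^{1/2}$. Bernstein's inequality gives $\|F_\xi\|_q\lesssim s^{5\theta}\|F_\xi\|_2$, and the upper bound follows.

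Now take $s$ to be a sufficiently large negative power of $H$. Apply Theorem \ref{T3} to $w_X$, after dilating by $1/(2H)$. At the cost of a factor $O(H^\eps)$, we pass to a subset $X'\subset X$ on whose convex hull $|Q|$ is smaller than any prescribed constant.

Let $\xi_0,\dots,\xi_j\in X'$ be an affine basis of the affine span of $X'$. The polynomial $Q(\xi_0+\sum t_i(\xi_i-\xi_0))$ has integer coefficients and bounded degree, and it is small on the standard simplex. So it is zero. Hence $Q$ vanishes on the affine span of $X'$. \qed

\end{document}
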